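\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\virt}{^{\mathrm{vir}}}
\newcommand{\wtil}{\widetilde}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\sHom}{\mathcal{H}om}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Standard, reduced and enumerative invariants]{Standard, reduced and enumerative invariants of Fano threefolds in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zinger compared standard and reduced Gromov-Witten (GW) invariants in genus one, and Lee and Oh proved the comparison algebraically for complete intersections of dimension 2 or 3. For threefolds, Pandharipande found a formula in every genus which would convert GW invariants into numbers of curves if the moduli spaces were ideal. In this paper, we find the exact genus up to which this formula counts curves through general points, on every smooth threefold with very ample anticanonical class. If $-K^3=2\gamma-2$, it does so in all curve classes for $g\le\gamma-2$. It fails for $g=\gamma-1$, and we compute the failure in every class. As a consequence, the conjectural higher genus comparison of standard and reduced invariants holds for Fano complete intersection threefolds with point insertions when $g\le\gamma-2$.
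\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties are defined over $\CC$. Let $X$ be a smooth projective threefold such that $H:=-K_X$ is very ample. Its \emph{genus} $\gamma\ge 3$ is defined by $H^3=2\gamma-2$, and $|H|$ embeds $X$ in $\PP^{\gamma+1}$. Let $\beta\in H_2(X,\ZZ)$ be a class with $H\cdot\beta=2m>0$, and put
\[
GW_{g,\beta}:=\int_{[\Mbar_{g,m}(X,\beta)]\virt}\prod_{i=1}^m ev_i^*[pt].
\]
Following Pandharipande \cite{Pan99}, define the \emph{Gopakumar-Vafa invariants} $n_{g,\beta}$ by
\begin{equation}\label{GV}
GW_{g,\beta}=\sum_{h=0}^g c_{h}(g-h)\,n_{h,\beta},\qquad
\sum_{j\ge0}c_{h}(j)u^{2j}=\left(\frac{\sin(u/2)}{u/2}\right)^{2h-2+2m}.
\end{equation}
On the other hand, let $E_{g,\beta}$ be the number of integral curves in $X$ of class $\beta$ and geometric genus $g$ which pass through $m$ general points. The curves are counted without signs or multiplicities, and a priori $E_{g,\beta}$ may be infinite.

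We compare these two numbers. Below, $H^2$ is regarded as a curve class.

\begin{theo}\label{main}
Let $X$ be a smooth projective threefold with $H=-K_X$ very ample, and let $H\cdot\beta=2m>0$.
\begin{enumerate}
\item If $g\le\gamma-2$, then $n_{g,\beta}=E_{g,\beta}$. The same holds for all $g$ if $m\le\gamma-1$ and $\beta\ne H^2$.
\item If $m\ge\gamma$ and $\beta':=\beta-H^2$, then
\[
n_{\gamma-1,\beta}-E_{\gamma-1,\beta}=(6\gamma+18)\binom{m}{\gamma-1}(H\cdot\beta')\,E_{0,\beta'}.
\]
\item If $\beta=H^2$, then $E_{\gamma-1,\beta}$ is infinite, and
\[
n_{g,\beta}=\begin{cases}28-4\gamma-\chi_{top}(X)& g=\gamma-1,\\ 1& g=\gamma,\\ 0& g>\gamma.\end{cases}
\]
\end{enumerate}
\end{theo}

\noindent We do not assume that $X$ is general in its family. By (3), the bound $\gamma-2$ is sharp for every $X$. For the Fano complete intersections the numbers are as follows.
\[
\begin{array}{c|ccccccc}
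X&\PP^3&(2)&(2,2)&(3)&(2,2,2)&(2,3)&(4)\\ \hline
\gamma-2&31&26&15&11&3&2&1\\
n_{\gamma-1,H^2}&-108&-88&-40&-18&32&48&72
\end{array}
\]
The first four values of $n_{\gamma-1,H^2}$ are negative, so they are not the cardinality of any set of curves.

The closest published result is in \cite[\S0.4]{Pan99}. There, Pandharipande derived \eqref{GV} with enumerative numbers in place of $n_{h,\beta}$ under three ideal assumptions on the moduli spaces. He observed that they hold for $\PP^3$ in genus at most two, with arbitrary incidence conditions. In \cite[Theorem 1.5]{Zin11}, Zinger proved that $n_{g,\beta}$ is always a signed count of pseudoholomorphic curves for a generic almost complex structure. Theorem \ref{main} concerns the given complex structure instead. For del Pezzo surfaces, the enumerative meaning of GW invariants was studied in all genera by Vakil \cite{Vak00}. For $\PP^3$, Vogt \cite{Vog18} determined which Brill-Noether curves pass through the expected number of general points.

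\subsection{Reduced invariants}\label{introred}

In genus one, \eqref{GV} reads
\[
GW_{1,\beta}-n_{1,\beta}=\frac{2-H\cdot\beta}{24}\,GW_{0,\beta}.
\]
Zinger's comparison theorem \cite{Zin08} identifies $n_{1,\beta}$ with the reduced invariant. Algebraic proofs of the comparison were given by Chang and Li \cite{CL15} for the quintic, by Coates and Manolache \cite{CM18} for Calabi-Yau threefolds, and by Lee and Oh \cite{LO18} for complete intersections of dimension 2 or 3.

Let $X=\{f_1=\dots=f_c=0\}\subset\PP^n$ be a complete intersection, and let $\beta$ have degree $d>2g-2$. Hu and Li \cite{HL11}, and Cobos Rabano, Mann, Manolache and Picciotto \cite{CMMP}, defined reduced invariants $GW^{red}_{g,\beta}$ in any genus. One takes the closure $\Mbar^{red}_{g,m}(\PP^n,d)$ of the locus of maps with smooth domain. After a blow-up, the sheaf $\pi_*ev^*\bigoplus_i\cO(\deg f_i)$ on this locus extends to a vector bundle, and the reduced class is its Euler class localized by $(f_1,\dots,f_c)$. For Fano threefolds it is conjectured that \eqref{GV} holds with $GW^{red}_{h,\beta}$ in place of $n_{h,\beta}$; see \cite[Introduction]{CMMP}, where the known cases listed are genus one and, for quasimaps, genus two.

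\begin{coro}\label{reduced}
Let $X\subset\PP^n$ be a smooth Fano complete intersection threefold. Let $\beta$ be a class of degree $d>2g-2$ with $H\cdot\beta=2m>0$. If $g\le\gamma-2$, then
\[
GW^{red}_{g,\beta}=E_{g,\beta}\qquad\text{and}\qquad
GW_{g,\beta}=\sum_{h=0}^g c_h(g-h)\,GW^{red}_{h,\beta}.
\]
For $X=\PP^n=\PP^3$, the second equality fails for $g=32$ and every $d>62$.
\end{coro}

\subsection{Regular and exceptional curves}\label{introdecomp}

Fix a general point $p=(p_1,\dots,p_m)\in X^m$. For an integral curve $C\subset X$, let $h(C)$ be its geometric genus and let $k(C)$ be the number of points $p_i$ on it. A \emph{curve section} is a one-dimensional scheme-theoretic intersection of $X$ with a linear subspace of codimension two in $\PP^{\gamma+1}$. It is connected, its class is $H^2$, its dualizing sheaf is the restriction of $H$, and its arithmetic genus is $\gamma$.

\begin{defi}
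An integral curve $C\subset X$ is \emph{regular} if $H\cdot C=2k(C)$ and $k(C)>h(C)$. It is \emph{exceptional} if it is a curve section with $k(C)=\gamma-1\le h(C)$.
\end{defi}

Assume that
\begin{equation}\label{range}
g\le\gamma-2,\qquad\text{or}\qquad \beta\neq H^2\ \text{ and }\ \min(g,m)\le\gamma-1.
\end{equation}
We will see that every component of the image of a stable map through $p$ is regular or exceptional. Two inequalities are responsible. An obstructed curve through $k$ general points has genus at least $k$. By the trisecant lemma and Castelnuovo's bound, a curve of degree at most $2k$ through $k\le\gamma-2$ general points has genus less than $k$.

This gives a decomposition into open and closed substacks
\[
ev^{-1}(p)=M^{reg}\sqcup M^{exc}\subset\Mbar_{g,m}(X,\beta),
\]
where $M^{exc}$ consists of the maps whose image has an exceptional component. Since $GW_{g,\beta}$ is the degree of the zero-cycle $p^![\Mbar_{g,m}(X,\beta)]\virt$ on $ev^{-1}(p)$, we can write $GW_{g,\beta}=A^{reg}+A^{exc}$. We prove
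\begin{align}
A^{reg}&=\sum_{h=0}^g c_h(g-h)\,E_{h,\beta},\label{A:reg}\\
A^{exc}&=\begin{cases}(6\gamma+18)\binom{m}{\gamma-1}(H\cdot\beta')E_{0,\beta'}& g=\gamma-1,\ m\ge\gamma,\\ 0&\text{otherwise.}\end{cases}\label{A:exc}
\end{align}
As $c_h(0)=1$, these two equations imply parts (1) and (2) of Theorem \ref{main}. The decomposition is constructed in Sections \ref{general} and \ref{structure}. Sections \ref{regcont} and \ref{exccont} prove \eqref{A:reg} and \eqref{A:exc}. Part (3) is proved in Section \ref{netcont}, which is the only place where stable pairs are used.

\subsection{Remark}

Our results are restricted to point insertions on Fano threefolds. They do not describe genus $g\ge\gamma$ when $m\ge\gamma$, and they do not apply to Calabi-Yau threefolds. The hypotheses cannot simply be dropped. Plane quartics form a $17$-dimensional family in $\PP^3$, so with line conditions there is excess already in genus three. If $S$ is a del Pezzo surface of degree two, then $\PP^1\times S$ is Fano with $\gamma=7$, but $-K$ is not very ample. It has a pencil of genus one curves of anticanonical degree two through a general point.

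\section*{Notations}

\[
\begin{array}{l|l}
\hline
H,\ V & -K_X\text{ and }H^0(X,H);\ \dim V=\gamma+2\\
h(C),\ p_a(C) & \text{the geometric and arithmetic genus of }C\\
k(C) & \text{the number of points }p_i\text{ on }C\\
\langle C\rangle & \text{the linear span of }C\text{ in }\PP^{\gamma+1}\\
N_f & \text{the normal sheaf of a map }f\text{ to }X\\
\Lambda & \text{the linear span of some of the points }p_i\\
\Gamma_t,\ \Delta & \text{a net of curve sections and its discriminant}\\
P_n & \text{the moduli space of stable pairs of class }H^2\text{ with }\chi=n\\
\hline
\end{array}
\]

\section{Curves through general points}\label{general}

We only consider integral curves of $H$-degree at most $2m$. They form a bounded family. Hence their normalizations $f:\wtil C\to X$ are parametrized by a space $B$ of finite type, and we impose only finitely many open conditions on $p$. Every statement of this section also applies to each subset of $\{p_1,\dots,p_m\}$.

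Let $B^{fr}\subset B$ be the open set of immersions $f$ such that $H^1(N_f)=0$ and $N_f$ is globally generated. It is smooth of dimension $\chi(N_f)=H\cdot C$ at $f$, and the map from its universal curve to $X$ is smooth.

\subsection{Normal sheaves}

The idea of bounding the number of general points on a curve by quotients of its normal bundle goes back at least to Perrin \cite{Per87}.

\begin{lemm}\label{normal}
Let $C$ be an integral curve with normalization $f$, and put $k=k(C)$, $h=h(C)$. If $k>h$, then $H\cdot C\ge 2k$. If $C$ is regular, then the following hold.
\begin{enumerate}
\item We have $f\in B^{fr}$. The points $p_i\in C$ are smooth points of $C$, and $H^0(N_f(-\sum_{p_i\in C}p_i))=0$.
\item If $k\ge h+2$, then $C$ is smooth.
\end{enumerate}
There are only finitely many regular curves.
\end{lemm}

\begin{proof}
Choose preimages $x_1,\dots,x_k\in\wtil C$ of the points on $C$. Let $\bar N$ be the quotient of $N_f=f^*T_X/T_{\wtil C}$ by its torsion, and let $\tau$ be the length of the torsion.

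Stratify the space of $k$-pointed maps in $B$ by finitely many smooth varieties. By generic smoothness, the evaluation map to $X^k$ has surjective differential at every point of a general fibre. A first order deformation of $(f,x_1,\dots,x_k)$ gives a section of $N_f$, whose value at $x_i$ is the motion of $f(x_i)$ modulo the image of $df$. Hence
\begin{equation}\label{surj}
H^0(\bar N)\longrightarrow\bigoplus_{i=1}^k\bar N|_{x_i}\quad\text{is surjective.}
\end{equation}

Let $Z$ be an effective divisor on $\wtil C$ with $H^1(N_f(-Z))\neq0$. By Serre duality there is a nonzero map $\bar N\to\omega_{\wtil C}(Z)$. Its image $L$ is a quotient line bundle of $\bar N$, so \eqref{surj} gives
\[
k\le h^0(L)\le h^0(\omega_{\wtil C}(Z)).
\]
The right hand side equals $h$ if $\deg Z\le1$, and $h+1$ if $\deg Z=2$.

Suppose $k>h$. Then $H^1(N_f(-Z))=0$ whenever $\deg Z\le1$. In particular $h^0(\bar N)=H\cdot C-\tau$, and \eqref{surj} gives $H\cdot C-\tau\ge2k$. If $H\cdot C=2k$, then $\tau=0$ and \eqref{surj} is an isomorphism. Thus $f\in B^{fr}$ and $H^0(N_f(-\sum x_i))=0$. The pointed map is therefore isolated in its fibre over $X^k$, which proves the finiteness.

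The space of $k$-pointed maps of degree $2k$ in $B^{fr}$ has pure dimension $3k=\dim X^k$. So a general fibre of the evaluation map misses any given nowhere dense constructible subset of it. Applying this to the locus where some $f(x_i)$ is a singular point of the image completes the proof of (1).

If $k\ge h+2$, then $f$ lies in the open subset $B'\subset B^{fr}$ where $H^1(N_f(-Z))=0$ for all $Z$ of degree two. Over $B'$, the map $(f,x,y)\mapsto(f(x),f(y))$ is smooth for $x\neq y$. The preimage of the diagonal has dimension $\dim B'+2-3$. Hence the non-injective maps are nowhere dense in $B'$, and (2) follows in the same way.
\end{proof}

\begin{lemm}\label{moving}
Let $I,J\subset\{1,\dots,m\}$ be disjoint. Let $Z\subset X$ be a closed subset of dimension at most one, and let $T^0\subset X$ be a smooth locally closed surface. Suppose that both depend algebraically on $(p_j)_{j\in J}$ alone. Then a regular curve whose set of points is $\{p_i\}_{i\in I}$ is disjoint from $Z$, and its normalization is transverse to $T^0$.

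In particular, two regular curves with no common point $p_i$ are disjoint.
\end{lemm}

\begin{proof}
Fix $(p_j)_{j\in J}$. In the universal curve over $B^{fr}$, the preimage of $Z$ has codimension at least two, and the preimage of $T^0$ is smooth. By generic smoothness, the maps which meet $Z$ or are not transverse to $T^0$ are nowhere dense in $B^{fr}$. As in the previous proof, they do not occur for general $(p_i)_{i\in I}$. For the last statement, let $Z$ be the union of the finitely many curves which are regular for the points $(p_j)_{j\in J}$.
\end{proof}

\subsection{Linear spans}

We use two classical facts.
\begin{itemize}
\item A general linear subspace of dimension $\gamma-2=\operatorname{codim}X$ meets $X$ transversally in $2\gamma-2$ points in linear general position \cite[Ch.~III, \S1]{ACGH}. Since these points span it, the span of $\gamma-1$ general points of $X$ is such a subspace. It follows that the span of $k\le\gamma-2$ general points meets $X$, as a scheme, in these $k$ reduced points. This is the trisecant lemma.
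\item An integral curve of degree $e\le2r-1$ which spans $\PP^r$ has arithmetic genus at most $e-r$. This is the first range of Castelnuovo's bound \cite[Ch.~III]{Har82}.
\end{itemize}

\begin{lemm}\label{span}
Let $C$ be an integral curve with $k:=k(C)\le\gamma-1$ and $H\cdot C\le2k$. Then either $p_a(C)<k$, or $k=\gamma-1$ and $C$ is a curve section.
\end{lemm}

\begin{proof}
Put $e=H\cdot C$ and $r=\dim\langle C\rangle$. Let $\Lambda\cong\PP^{k-1}$ be the span of the points $p_i$ on $C$. As $\Lambda\cap X$ is finite, we have $r\ge k$. If $r\ge k+1$, or if $r=k$ and $e\le2k-1$, then $e\le 2r-1$ and $p_a(C)\le e-r\le k-1$.

In the remaining case, $r=k$ and $e=2k$. Then $\Lambda$ is a hyperplane in $\langle C\rangle$, so $\Lambda\cap C$ has length $2k$. The trisecant lemma forces $k=\gamma-1$. The scheme $X\cap\langle C\rangle$ has a finite hyperplane section, so it is a curve section. It is Cohen-Macaulay and has the same degree as $C$. Hence it equals $C$.
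\end{proof}

\begin{prop}\label{dichotomy}
Let $C$ be an integral curve with $\min(h(C),k(C))\le\gamma-1$.
\begin{enumerate}
\item We have $H\cdot C\ge2k(C)$. If equality holds, then $C$ is regular or exceptional.
\item If $C$ is regular and singular, then $h(C)=k(C)-1$. Moreover, either $k(C)\ge\gamma$, or $k(C)=\gamma-1$ and $C$ is a curve section.
\end{enumerate}
\end{prop}

\begin{proof}
Write $h=h(C)$ and $k=k(C)$. If $k>h$, then (1) follows from Lemma \ref{normal}. Suppose $k\le h$ and $H\cdot C\le 2k$. Then $k\le\gamma-1$ and $p_a(C)\ge k$. By Lemma \ref{span}, $C$ is exceptional, and in particular $H\cdot C=2k$.

In (2), Lemma \ref{normal} gives $h=k-1$. Then $p_a(C)\ge h+1=k$, and Lemma \ref{span} gives the rest.
\end{proof}

\section{Structure of the space of stable maps through general points}\label{structure}

\begin{prop}\label{cycles}
Let $\sum_ja_jC_j$ be an effective $1$-cycle of $H$-degree $2m$ whose support contains $p_1,\dots,p_m$. Assume $\min(h(C_j),k(C_j))\le\gamma-1$ for all $j$. Then every $a_j$ equals $1$, every $C_j$ is regular or exceptional, and every $p_i$ lies on exactly one component. Distinct regular components are disjoint.
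\end{prop}

\begin{proof}
By Proposition \ref{dichotomy},
\[
2m=\sum_ja_j\,H\cdot C_j\ge\sum_jH\cdot C_j\ge2\sum_jk(C_j)\ge2m.
\]
So all three inequalities are equalities. Now use the ampleness of $H$, Proposition \ref{dichotomy} and Lemma \ref{moving}.
\end{proof}

\subsection{The net of curve sections}\label{net}

Choose $\gamma-1$ of the points, and let $\Lambda$ be their span. Let $W\subset V$ be the three-dimensional space of linear forms vanishing on $\Lambda$. It defines a rational map $\phi:X\dashrightarrow\PP^2$, which is resolved by the blow-up $\wtil X$ of the $2\gamma-2$ reduced points of $\Lambda\cap X$. The fibres $\Gamma_t$ of $\wtil X\to\PP^2$ are exactly the curve sections through the chosen points. Each is smooth along $\Lambda\cap X$, which is a reduced Cartier divisor on it.

Let $\Delta\subset\PP^2$ be the set of $t$ for which $\Gamma_t$ is singular. Let $\Delta_1$ be the union of its one-dimensional components.

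\begin{lemm}\label{discriminant}
Every $\Gamma_t$ is integral. The curve $\Delta_1$ has degree $6\gamma+18$. It has a smooth dense open subset $\Delta^0$ such that, for $t\in\Delta^0$, the curve $\Gamma_t$ has a single singular point $z$, this point is a node, and the image of $d\phi_z$ is $T_t\Delta^0$.
\end{lemm}

\begin{proof}
Apply Proposition \ref{cycles} to the cycle of $\Gamma_t$ and the chosen points. It shows that $\Gamma_t$ is generically reduced, hence reduced. If $\Gamma_t$ were reducible, its components would be regular and so disjoint. But $\Gamma_t$ is connected.

A general line in $\PP^2$ corresponds to a general hyperplane section $S$ of $X$, which is a smooth K3 surface, together with a general pencil of hyperplane sections of $S$. This is a Lefschetz pencil, so each singular member has one node and no other singularity. The number $\delta$ of singular members is the degree of $\Delta_1$. Computing the Euler characteristic of $S$ blown up at the base points gives
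\[
24+(2\gamma-2)=2(2-2\gamma)+\delta,
\]
so $\delta=6\gamma+18$.

The nodes form a curve which is generically \'etale over $\Delta_1$. So for general $t\in\Delta_1$ the image of $d\phi_z$ contains $T_t\Delta_1$. Since $z$ is a node of the fibre, $d\phi_z$ has rank one.
\end{proof}

Let $T=\bigcup_{t\in\Delta_1}\Gamma_t$. Let $T^0\subset T$ be the set of points outside $\Lambda$ which are smooth points of some $\Gamma_t$ with $t\in\Delta^0$. The equation of $\Delta_1$ gives a section of $(6\gamma+18)H$ with zero set $T$, whose zero scheme is smooth along $T^0$. The complement of $T^0$ in $\bigcup_{t\in\Delta}\Gamma_t$ has dimension at most one.

\subsection{The decomposition}

\begin{prop}\label{fibre}
Assume \eqref{range}. The fibre $ev^{-1}(p)\subset\Mbar_{g,m}(X,\beta)$ is a disjoint union of the following open and closed substacks.
\begin{enumerate}
\item For each integral curve $C$ of class $\beta$ through $p$ with $h(C)\le g$, the substack $M_C$ of maps with image $C$. Such a curve is regular, and it is smooth if $h(C)<g$.
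\item A finite substack $M^{exc}$, which is empty unless $g=\gamma-1$ and $m\ge\gamma$. In that case its points correspond bijectively to the triples $(J,R,x)$ such that
\begin{itemize}
\item $J\subset\{1,\dots,m\}$ has $\gamma-1$ elements;
\item $R$ is a rational curve of class $\beta'$ through the points $p_i$, $i\notin J$;
\item $x\in R\cap T$, where $T$ is the surface defined by $(p_j)_{j\in J}$.
\end{itemize}
The curve $R$ is smooth and regular, and it meets $T$ transversally at points of $T^0$. The stable map is obtained by gluing $R$ to the normalization of $\Gamma_{\phi(x)}$ at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
The components of the image of a stable map of genus $g$ have geometric genus at most $g$. So Proposition \ref{cycles} applies to the image cycle of any map in $ev^{-1}(p)$.

Suppose that no component is exceptional. The image is connected, so it is a single regular curve $C$. If $C$ is singular, then $h(C)=m-1$ by Proposition \ref{dichotomy}, and there are two cases. If $m\ge\gamma$, then $h(C)\ge\gamma-1\ge g$. If $m=\gamma-1$, then $\beta=H^2$, and \eqref{range} gives $g\le\gamma-2=h(C)$. In both cases $h(C)=g$.

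Suppose that some component $\Gamma$ is exceptional. Then $g\ge\gamma-1$, so $\beta\neq H^2$ by \eqref{range}. Hence there is another component, $m\ge\gamma$, and $g=\gamma-1=h(\Gamma)$. In particular $\Gamma$ is a singular member of the net defined by the points on it. Since $\Gamma$ accounts for the whole genus, the domain is a tree of smooth curves, and all other components $R_1,\dots,R_l$ of the image are rational and regular. They are smooth by Proposition \ref{dichotomy}. They are pairwise disjoint, so each of them meets $\Gamma$.

By Lemma \ref{moving}, the curve $R_1$ meets $\bigcup_{t\in\Delta}\Gamma_t$ only in $T^0$, and does so transversally. Thus the points $p_i$ on $\Gamma\cup R_1$ determine $\Gamma$ up to finitely many choices. By Lemma \ref{moving} again, $R_2$ would miss all of these curves. So $l=1$.

A maximal contracted subtree of the domain could be attached at most once to each of the two remaining components. It could carry at most one marked point, and none if it were attached to both, since each $p_i$ lies on only one component. Stability therefore excludes contracted components, and the map has the form stated in (2). Conversely, for every triple $(J,R,x)$ the curve $R$ is regular, so the same arguments apply to it and the triple gives such a map.

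Only finitely many image cycles occur. Hence the pieces are open and closed.
\end{proof}

We put $M^{reg}:=\bigsqcup_CM_C$.

\section{Contribution from regular part: Proof of \eqref{A:reg}}\label{regcont}

We use the following result of Pandharipande; see also \cite[Theorem 1.2 and \S1.2]{Zin11}.

\begin{theo}[{\cite[Theorem 3 and \S3]{Pan99}}]\label{ghost}
Let $C\subset X$ be a smooth curve of genus $h\le g$ and class $\beta$ through $p_1,\dots,p_m$. Suppose that $\Mbar_{h,m}(X,\beta)$ is smooth of the expected dimension at $(C,p_1,\dots,p_m)$, and that the conditions $ev_i=p_i$ are transverse there. Then the stable maps with image $C$ contribute $c_h(g-h)$ to $GW_{g,\beta}$.
\end{theo}

Let $C$ be as in Proposition \ref{fibre}(1), with normalization $f$ and $h=h(C)$. By Lemma \ref{normal}, the markings on $\wtil C$ are unique, and
\[
H^1(N_f)=0,\qquad H^0\bigl(N_f(-p_1-\dots-p_m)\bigr)=0.
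\]
Hence $\Mbar_{h,m}(X,\beta)$ is smooth of dimension $3m$ at $f$, and $ev$ is \'etale there.

If $h=g$, then $M_C$ is a reduced point without automorphisms, and it contributes $1=c_g(0)$. If $h<g$, then $C$ is smooth, and $M_C$ contributes $c_h(g-h)$ by Theorem \ref{ghost}. Summing over $C$ gives \eqref{A:reg}.

\begin{proof}[Proof of Corollary \ref{reduced}]
The reduced class is supported on $\Mbar_{g,m}(X,\beta)\cap\Mbar^{red}_{g,m}(\PP^n,d)$. On the locus of smooth domains we have $H^1(f^*\cO(l))=0$ for all $l>0$, since $d>2g-2$. So on this locus the reduced class agrees with the standard virtual class \cite{KKP03}.

We claim that $M_C$ is disjoint from $\Mbar^{red}_{g,m}(\PP^n,d)$ when $h(C)<g$. Suppose that a map in $M_C$ is a limit of maps $f_s$ from smooth curves of genus $g$. The limit cycle $[C]$ is reduced, so $f_s$ is birational onto its image $C_s$ for general $s$. The flat limit $Z$ of the curves $C_s$ contains $C$ and agrees with it outside a finite set. Therefore
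\[
1-h(C)=\chi(\cO_C)\le\chi(\cO_Z)=\chi(\cO_{C_s})\le1-g,
\]
a contradiction. Thus only the reduced points $M_C$ with $h(C)=g$ contribute, and $GW^{red}_{g,\beta}=E_{g,\beta}$. The same holds in every genus $h\le g$, so \eqref{A:reg} gives the comparison formula.

For $X=\PP^n=\PP^3$, the reduced class is the fundamental class of an irreducible space of dimension $3m$, whose general point is a birational map from a smooth curve. Hence $GW^{red}_{g,d}=E_{g,d}$ for all $g\le 32$ when $d>62$. By Theorem \ref{main}(2), whose proof is completed in the next section, the two sides of the comparison formula in genus $32$ differ by
\[
864\,(d-16)\binom{2d}{32}E_{0,d-16}.
\]
This is positive, since a rational space curve of degree $e\ge3$ passes through $2e$ general points \cite{Vog18}.
\end{proof}

\section{Contribution from exceptional part: Proof of \eqref{A:exc}}\label{exccont}

We may assume $g=\gamma-1$ and $m\ge\gamma$. There are $\binom{m}{\gamma-1}$ choices of $J$, then $E_{0,\beta'}$ choices of $R$, and then $(6\gamma+18)H\cdot\beta'$ choices of $x$. So \eqref{A:exc} follows from the next proposition.

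\begin{prop}\label{multone}
Each point of $M^{exc}$ contributes $1$ to $GW_{\gamma-1,\beta}$.
\end{prop}

Fix a triple $(J,R,x)$ and put $\Gamma=\Gamma_{\phi(x)}$. Let $\nu:\wtil\Gamma\to X$ be the normalization, and let $a,b\in\wtil\Gamma$ be the points over the node $z$. Write $\Gamma=\{s_1=s_2=0\}$, where $s_1,s_2\in W$ and $ds_2$ vanishes at $z$. By Lemma \ref{discriminant}, the line $s_2=0$ is tangent to $\Delta^0$ at $\phi(x)$. Hence $T_xT=\ker(ds_2)_x$. Since $R$ is transverse to $T$, we have
\begin{equation}\label{transverse}
ds_2(T_xR)\neq0.
\end{equation}

\begin{lemm}\label{splitting}
The map $(ds_1,ds_2)$ induces an isomorphism
\[
N_\nu\cong\nu^*H\oplus\nu^*H(-a-b),\qquad\text{and}\qquad \nu^*H(-a-b)\cong\omega_{\wtil\Gamma}.
\]
A nonzero section of $\nu^*H$ which vanishes at all $p_j$, $j\in J$, has no zero outside $\Lambda$.
\end{lemm}

\begin{proof}
We have $\omega_\Gamma\cong H|_\Gamma$, so $\omega_{\wtil\Gamma}\cong\nu^*H(-a-b)$. Since $ds_2$ vanishes at $z$, the map $(ds_1,ds_2)$ takes values in the stated bundle. It is an isomorphism away from $a$ and $b$. Both bundles have degree $H\cdot\Gamma+\deg\omega_{\wtil\Gamma}$, so it is an isomorphism everywhere.

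The line bundle $\nu^*H$ has degree $2\gamma-2$ on a curve of genus $\gamma-1$, so $h^0(\nu^*H)=\gamma$. Its sections are therefore the linear forms on $\langle\Gamma\rangle\cong\PP^{\gamma-1}$. A nonzero linear form vanishing at the points $p_j$ is an equation of the hyperplane $\Lambda\subset\langle\Gamma\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{multone}]
The stable map $f:\wtil\Gamma\cup_xR\to X$ is unramified and has no automorphisms. Its normal sheaf $N_f$ is locally free, and the tangent space to $ev^{-1}(p)$ at $f$ is $H^0(N_f(-\sum p_i))$. It suffices to show that this space is zero. Indeed, $\Mbar_{\gamma-1,m}(X,\beta)$ has dimension at least $3m$ at $f$, so it is then smooth of dimension $3m$ and $ev$ is \'etale at $f$.

We recall the local description of $N_f$ at a node \cite[\S2]{GHS03}. The restriction of $N_f$ to either component is the sheaf of sections of the normal bundle of that component with at most a simple pole at $x$, in the direction of the other component. A section of $N_f$ has a pole on one component if and only if it has a pole on the other. A section without a pole vanishes in the fibre $N_f|_x$ if and only if its value at $x$ lies in the direction of the other component.

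Let $v\in H^0(N_f(-\sum p_i))$. Using Lemma \ref{splitting}, write $v|_{\wtil\Gamma}=(v_1,v_2)$. If $v$ had a pole at $x$, then by \eqref{transverse} the differential $v_2$ would have a simple pole at $x$ and no other pole. This contradicts the residue theorem. So $v$ has no pole on either component. As $R$ is regular, Lemma \ref{normal} gives $v|_R=0$.

Now $v_2$ is a section of $\nu^*H$ which vanishes at the points $p_j$ and at $a$. Since $z\notin\Lambda$, Lemma \ref{splitting} gives $v_2=0$. Since $v$ vanishes in $N_f|_x$, the vector $(v_1(x),0)$ lies in the direction of $R$. By \eqref{transverse}, $v_1(x)=0$. As $x\notin\Lambda$, Lemma \ref{splitting} gives $v_1=0$.
\end{proof}

\section{Contribution from the net: Proof of Theorem \ref{main}(3)}\label{netcont}

Let $\beta=H^2$, so that $m=\gamma-1$. The curves $\Gamma_t$, $t\in\Delta^0$, show that $E_{\gamma-1,\beta}$ is infinite. We compute the virtual numbers with stable pairs. The calculation is modelled on the treatment of the Katz-Klemm-Vafa formula in \cite[Appendix B]{PT10}.

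Let $P_n$ be the moduli space of stable pairs $\cO_X\to F$ of class $H^2$ with $\chi(F)=n$ \cite{PT09}. Let $\mathbb F$ be the universal sheaf, and put
\[
a_n:=\int_{[P_n]\virt}\prod_{i=1}^m\mathrm{ch}_2\bigl(\mathbb F|_{P_n\times\{p_i\}}\bigr),
\]
where the restrictions are derived. Pardon proved the following for threefolds with nef anticanonical class \cite[\S1.4]{Par23}. The series $\sum a_nq^n$ is a rational function, and under $-q=e^{iu}$ the function $(-q)^{-m}\sum a_nq^n$ equals $(-iu)^{2m}$ times the GW series for possibly disconnected domains without contracted connected components. Moreover, in each class only finitely many $n_{h,\beta}$ are nonzero \cite[Appendix A]{DIW}. Since $(2\sin(u/2))^2=(1+q)^2/q$, we obtain
\begin{equation}\label{MNOP}
\sum_na_nq^n=\sum_hn_{h,\beta}\,q^{1-h}(1+q)^{2h-2+2m}+(\text{disconnected terms}).
\end{equation}

Each disconnected term is a product of at least two sums of the same form, for classes $\beta_j$ with $H\cdot\beta_j=2m_j$ and $\sum m_j=m$. By Theorem \ref{main}(1) and Lemma \ref{span}, we have $n_{h,\beta_j}=0$ for $h\ge m_j$. So these terms have order at least $\sum(2-m_j)\ge5-\gamma$ in $q$.

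\begin{prop}\label{pairs}
We have $a_n=0$ for $n<1-\gamma$, and
\[
a_{1-\gamma}=1,\qquad a_{2-\gamma}=24-\chi_{top}(X).
\]
\end{prop}

Given this, \eqref{MNOP} shows that $n_{h,\beta}=0$ for $h>\gamma$, that $n_{\gamma,\beta}=1$, and that
\[
n_{\gamma-1,\beta}+(4\gamma-4)=24-\chi_{top}(X).
\]
This is Theorem \ref{main}(3).

To prove the proposition, let $G\subset\Gr(2,V)$ be the open set of subspaces $U$ whose base locus $\Gamma_U$ is an integral curve. We also write $U$ for the tautological bundle. Let $\pi:\cC\to G$ be the universal curve. It is smooth as a variety, being open in a Grassmann bundle over $X$.

\begin{lemm}\label{open}
The assignments $U\mapsto\cO_{\Gamma_U}$ and $(U,x)\mapsto\sHom(\mathfrak m_x,\cO_{\Gamma_U})$ identify $G$ and $\cC$ with open subschemes of $P_{1-\gamma}$ and $P_{2-\gamma}$. They contain all pairs in these two spaces whose support is some $\Gamma_U$.
\end{lemm}

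\begin{proof}
On a family of integral Gorenstein curves, $\sHom(-,\cO)$ is a duality on flat families of torsion-free sheaves, compatible with base change. So stable pairs on the fibres of $\pi$ with cokernel of length $l$ are parametrized by the relative Hilbert scheme of $l$ points; compare \cite[Appendix B]{PT10}. This is $G$ for $l=0$ and $\cC$ for $l=1$. It remains to show that every deformation of such a pair on $X$ lies on a unique family of curves $\Gamma_U$.

Let $F$ be one of these sheaves, supported on $\Gamma=\Gamma_U$. We have $h^0(F\otimes H)=\gamma$. This is clear for $l=0$. For $l=1$ it follows from Riemann-Roch and $h^1(F\otimes\omega_\Gamma)=h^0(\mathfrak m_x)=0$. The kernel of $V\to H^0(F\otimes H)$ is $U$, so this map is surjective. For $I^\bullet=[\cO_X\to F]$ we get
\[
H^0(I^\bullet\otimes H)=U,\qquad H^1(I^\bullet\otimes H)=0.
\]
By base change, $U$ extends uniquely, in any deformation, to a rank two subbundle of $V\otimes\cO$ which annihilates the section of $F$. The family $F$ is flat with pure fibres, and it is generated by its section away from finitely many points in each fibre. Hence the subbundle annihilates $F$.
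\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
Using localized Chern characters \cite[\S18.1]{Ful98}, the integrand of $a_n$ is supported on the pairs whose support curve $C$ contains all the $p_i$. By Proposition \ref{cycles} and Lemma \ref{span}, either $C=\Gamma_t$ for some $t$, or $C$ is a disjoint union of integral curves $C_j$ with $p_a(C_j)<k(C_j)$. In the second case
\[
n\ge\chi(\cO_C)\ge\sum_j(2-k(C_j))\ge3-\gamma.
\]
So only the curves $\Gamma_t$ occur for $n\le2-\gamma$. As $\chi(\cO_{\Gamma_t})=1-\gamma$, we get $a_n=0$ for $n<1-\gamma$. By Lemma \ref{open}, the other two numbers can be computed on the smooth varieties $G$ and $\cC$.

On $G$, the insertion at $p_i$ is the localized Euler class of the section of $U^\vee\otimes H|_{p_i}$ given by evaluation at $p_i$. The $m$ sections cut out $\Gr(2,W)\cong\PP^2$ transversally. On $\cC$ the insertions are pulled back from $G$, because a sheaf supported at a point of $X$ has no $\mathrm{ch}_2$. The preimage of $\Gr(2,W)$ under the flat map $\pi$ is $\wtil X$. Thus
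\[
a_{1-\gamma}=\int_{\Gr(2,W)}c_2(Ob_0),\qquad a_{2-\gamma}=\int_{\wtil X}c_3(Ob_1),
\]
where $Ob_0$ and $Ob_1$ are the obstruction bundles on $G$ and $\cC$.

We compute them in $K$-theory. Write $\chi(-,-)$ for the class of $R\mathrm{Hom}$ along $X$. The virtual tangent bundle is $\chi(\cO,\cO)-\chi(I^\bullet,I^\bullet)$. Let $N=U^\vee\otimes H$ be the normal bundle of $\cC$ in $G\times X$. Then $\omega_\pi=H\otimes\det U^\vee$, so $R^1\pi_*H=\det U$.

On $G$, the Koszul resolution of $\cO_\Gamma$ gives $\chi(\cO,\cO)-\chi(I_\Gamma,I_\Gamma)=R\pi_*N$. Since $T_G=\pi_*N$, we obtain
\[
Ob_0=R^1\pi_*N=U^\vee\otimes\det U=U.
\]
Hence $a_{1-\gamma}=1$.

On $\cC$, duality identifies the cokernel of $\cO_\Gamma\to F$ with $L\otimes\cO_x$, where $L=\omega_\pi^{-1}$. So $I^\bullet=I_\Gamma-L\otimes\cO_x$. We have $L\otimes N=U$ and $L\otimes\det N=H$. The Koszul resolution and Serre duality give
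\begin{align*}
\chi(I_\Gamma,L\otimes\cO_x)&=L\otimes(N-\det N)=U-H,\\
\chi(L\otimes\cO_x,I_\Gamma)&=-H\otimes(U-H)^\vee=1-N,\\
\chi(\cO_x,\cO_x)&=1-T_X+\wedge^2T_X-H.
\end{align*}
The virtual tangent bundle is therefore $R\pi_*N+U-N+T_X-\wedge^2T_X$. Subtracting it from $T_\cC=\pi_*N+T_X-N$ and using $R^1\pi_*N=U$, we find $Ob_1=\wedge^2T_X$. The map $\wtil X\to X$ is birational, and $\int_Xc_1c_2=24\chi(\cO_X)=24$. Hence
\[
a_{2-\gamma}=\int_Xc_3(\wedge^2T_X)=\int_X(c_1c_2-c_3)=24-\chi_{top}(X).\qedhere
\]
\end{proof}

\end{document}
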